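# Real time from Euclidean samples: a polynomial-time algorithmic quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a classical randomized algorithm for real-time correlation functions of the continuum $\varphi^4$ theory in $1+1$ dimensions and infinite volume. At bounded energy its running time is polynomial in the inverse accuracy and in the time and distance involved. This holds for every coupling below the critical one. For small coupling we deduce a polynomial-time algorithm for scattering amplitudes, elastic or inelastic, with arbitrarily fine momentum resolution. Thus an interacting relativistic field theory is algorithmic in the sense proposed by Skopenkov and Ustinov. At fixed energy, the quantum algorithm of Jordan, Lee, and Preskill has at most a polynomial advantage for these quantities.

## 1. Introduction

We compute the motion of interacting relativistic particles by sampling a lattice model in imaginary time. The samples define a matrix of polynomial size, which takes the place of the Hamiltonian (see Algorithm 1).

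### 1.1. Motivation

Skopenkov and Ustinov [1] call a field theory *algorithmic* if each measurable quantity can be predicted, to any prescribed accuracy $\delta$, by a precisely stated procedure. They give such a procedure for the free electron propagator and regard it as a first step: that propagator is not measurable, and the running time is not considered. The quantity they ultimately ask for [1, §10] is a scattering probability of interacting particles.

The obstacle is cancellation. Real-time path weights oscillate. Imaginary-time weights are positive, but analytic continuation to real time $s$ amplifies errors exponentially in $s$. Scattering requires $s\to\infty$.

### 1.2. Background

**Constructive theory.** Glimm, Jaffe, and Spencer [3] constructed the weakly coupled $\varphi^4_2$ theory and its particles, so that Haag–Ruelle scattering theory applies [4, 11]. Its perturbation series diverges. The sequel [2] to [1] introduces an interaction on a real-time lattice and treats it by a perturbation expansion.

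**From imaginary to real time.** Maiani and Testa [12] showed that amplitudes cannot be read off directly from Euclidean asymptotics. Lüscher [13] extracted elastic phases from finite-volume energies. Barata–Fredenhagen [14] and Patella–Tantalo [15] represented general amplitudes as limits of linear combinations of Euclidean correlators. These works do not bound the running time.

**Quantum algorithms.** Jordan, Lee, and Preskill [16] proposed a polynomial-time quantum algorithm for $\varphi^4$ scattering. They found it exponentially faster than known classical methods at high precision and at strong coupling. With many particles and external sources the problem is as hard as quantum computation [17].

**Random bases.** Diagonalizing a matrix of Euclidean amplitudes between random configurations is the heuristic *Monte Carlo Hamiltonian* method [18]. Our basis vectors are the typical thermal states of White [19]. Approximating an operator of small effective rank by sampling is standard [20] and underlies Tang's classical versions of quantum algorithms [21]. Our sampler combines ideas of Bauerschmidt–Dagallier [10] with those of [22].

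### 1.3. Contributions

We prove polynomial bounds for real-time correlation functions (Theorem 1), scattering amplitudes (Theorem 2), and lattice theories in any dimension (Theorem 3). The central estimate is Lemma 3. It says that the Gibbs state is almost pure at an inverse temperature logarithmic in the volume and only doubly logarithmic in the inverse lattice step. We are not aware of an earlier polynomial-time classical algorithm with a proved error bound for scattering in a non-integrable continuum field theory.

We treat the $\varphi^4$ interaction, not the electrodynamics envisaged in [1]. The degree of our polynomial grows with the energy.

### 1.4. Organization of the paper

Statements are in §§2–4, open problems in §5, and all proofs in §6. *Time* means the number of arithmetic operations, evaluations of elementary and input functions, and draws of uniform or normal random variables.

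## 2. Motion in real time

> **Question:** what are the correlations of the field at distant points and times?
> **Assumptions:** one space dimension, bounded energy, subcritical coupling.
> **Results:** a polynomial-time algorithm in the continuum and infinite volume.

### 2.1. Definitions

**Definition 1** (Euclidean lattice). Fix a coupling $\lambda>0$. Let the step $a$ be a negative power of $3$, the length $\ell$ a positive power of $3$, and $t$ an even positive integer. On the torus $(a\mathbb Z/t\mathbb Z)\times(a\mathbb Z/\ell\mathbb Z)$ consider the probability measure proportional to $e^{-A(\varphi)}d\varphi$, where
$$A(\varphi)=\frac12\sum_{z\sim z'}(\varphi_z-\varphi_{z'})^2+a^2\sum_z\Big(\frac{1-\mu}{2}\varphi_z^2+\lambda\varphi_z^4\Big),\qquad \mu=12\lambda c_a,\quad c_a=\frac1{4\pi}\log\frac{32}{a^2}.$$
Put $G(z,z')=\langle\varphi_z\varphi_{z'}\rangle$. The coupling is *subcritical* if the susceptibility $a^2\sum_{z'}G(z,z')$ is bounded uniformly for all small $a$ and all large $\ell,t$.

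The number $c_a$ is, up to $O(a)$, the variance of the free field of unit mass on $a\mathbb Z^2$. Distances $|z-z'|$ are taken in the maximum norm.

**Proposition 1.** (A) Every sufficiently small $\lambda>0$ is subcritical.

(B) For each subcritical $\lambda$ there are $\gamma\in(0,1/2]$ and $\chi$ such that, for all small $a$ and large $\ell,t$,
$$a^2\sum_{z'}e^{\gamma|z-z'|}G(z,z')\le\chi. \tag{1}$$

**Definition 2** (Continuum theory [4, 5]). Let $H_0$ be the free Hamiltonian of unit mass on the circle of length $\ell$. Put
$$H=H_0+\lambda\int{:}\varphi(x)^4{:}\,dx-\mathrm{const},$$
where the constant makes the energy of the ground state $\Omega$ zero. Fix $k\ge1$ and smooth functions $\zeta_1,\dots,\zeta_k$ supported in an interval $(-E,E)$.

An *input of size $R\ge1$* consists of times $s_1,\dots,s_k\in[-R,R]$ and functions $g_0,\dots,g_k$ supported in $[-R,R]$ with $|g_j|,|g_j'|\le R$. With $f_j(\xi)=e^{-is_j\xi}\zeta_j(\xi)$, its *correlation function* is
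$$w_\ell=\big\langle\Omega,\ \varphi(g_0)f_1(H)\varphi(g_1)\cdots f_k(H)\varphi(g_k)\,\Omega\big\rangle. \tag{2}$$

### 2.2. The algorithm

**Theorem 1** (Real-time correlations). Let $\lambda$ be subcritical. For each input the limit $w_\infty=\lim_{i\to\infty}w_{3^i}$ exists. There is a classical randomized algorithm which, given $\delta\in(0,1/2)$ and an input of size $R$, finds $w_\infty$ within $\delta$ with probability at least $2/3$, in time $O\big((R/\delta)^C\big)$. The constants depend only on $\lambda,k,\zeta_1,\dots,\zeta_k$.

For two rows $u,u'\in\mathbb R^{\ell/a}$, let $Z(u,u')$ be the partition function of the strip $0\le s\le t$ with boundary rows $u,u'$. Terms of the action lying in a boundary row get weight $1/2$. Put
$$\Gamma(u,u')=\frac{Z(u,u')}{\sqrt{Z(u,u)Z(u',u')}},\qquad F_j(r)=\begin{cases}f_j(-t^{-1}\log r),&r>0,\\0,&r\le0.\end{cases}$$

**Algorithm 1.** The integers $\ell_0,Q,Q'$ are large constants. Let $\ell$ be the least power of $3$ exceeding $\max\{\ell_0,R^2,10/\delta\}$. Set $a=\ell^{-2Q}$, $t=2\lceil2\gamma^{-1}\log\ell\rceil$, and $M=\ell^Q$.

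1. Sample $M$ independent configurations on the torus. Keep their time-zero rows $u^1,\dots,u^M$.
2. Compute all $\Gamma(u^i,u^{i'})$ within $\ell^{-Q'}$. Form the symmetric matrix $\widehat\Gamma=\big(\Gamma(u^i,u^{i'})/M\big)$.
3. Find its largest eigenvalue $p$ and a unit eigenvector $v$. Let $D_j$ be the diagonal matrix with entries $a\sum_xg_j(x)u^i_x$.
4. Output $\big\langle v,\ D_0F_1(\widehat\Gamma/p)D_1\cdots F_k(\widehat\Gamma/p)D_k\,v\big\rangle$.

Steps 1 and 2 are implemented in §6.2.

### 2.3. Physical interpretation

Integrals of (2) over the times give the Wightman functions for test functions with compact support in momentum space. These describe sources and detectors with bounded energy transfer.

A massive system in a box has only polynomially many states of bounded energy. The random rows probe all of them, although we never identify these states or assume that they consist of particles.

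## 3. Scattering

> **Question:** what is the amplitude for given wave packets in the far past to become given wave packets in the far future?
> **Assumptions:** there is an isolated particle, and the velocities within each group are distinct.
> **Results:** a polynomial-time algorithm, unconditional for small coupling.

Say that a subcritical $\lambda$ *has a particle* if the following conditions hold.

- The numbers $w_\infty$ are given by (2) in a Wightman theory on the line.
- In that theory $\|(H+1)^{-1/2}\varphi(g)(H+1)^{-1/2}\|$ is bounded by a Schwartz norm of $g$.
- The mass spectrum of the two-point function consists of an atom at $m>0$, of weight $\mathsf Z>0$, and a part contained in $[m_1,\infty)$ with $m_1>m$.

Fix disjoint compact momentum intervals $I_1,\dots,I_n$, and disjoint compact intervals $I_{n+1},\dots,I_{n+n'}$. For smooth one-particle wave functions $\psi_j$ supported in $I_j$, the Haag–Ruelle amplitude is
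$$\mathcal A=\big\langle\psi_{n+1},\dots,\psi_{n+n'};\,\mathrm{out}\ \big|\ \psi_1,\dots,\psi_n;\,\mathrm{in}\big\rangle.$$

**Theorem 2** (Scattering amplitudes). Every sufficiently small $\lambda>0$ has a particle. For each $\lambda$ having a particle and each choice of intervals, there are $r,C$ and a classical randomized algorithm with the following property. Given $\delta\in(0,1/2)$, $R\ge1$, and wave functions with $\|\psi_j\|_{C^r}\le R$, it finds $\mathcal A$ within $\delta$ with probability at least $2/3$, in time $O\big((R/\delta)^C\big)$.

For normalized packets, $|\mathcal A|^2$ is the transition probability. Packets of momentum width $\sigma$ have $R=O(\sigma^{-r-1/2})$, so resolution also has polynomial cost. The numbers $n$ and $n'$ may differ.

## 4. Higher dimensions

> **Question:** does the method need one space dimension?
> **Assumptions:** the lattice step is now fixed.
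> **Results:** the same bound in any dimension, including $3+1$.

On $\mathbb Z^{d+1}$ take the action $\frac12\sum(\varphi_z-\varphi_{z'})^2+\sum(\frac\sigma2\varphi_z^2+\lambda\varphi_z^4)$ with $\sigma\in\mathbb R$ and $\lambda>0$. Let $e^{-H}$ be the transfer operator divided by its norm. Define $w_\ell$ by (2), with $g_j$ supported in $[-R,R]^d$ and bounded by $R$.

**Theorem 3.** Suppose that (1), with $a=1$, holds on all large tori. Then the conclusions of Theorem 1 hold for this lattice theory. The assumption is satisfied for every $\sigma>0$ and every $\lambda>0$.

## 5. Open problems

**Problem 1.** Prove Theorem 2 for the mesons of $(1+1)$-dimensional electrodynamics.

**Problem 2.** Extend Theorem 1 to the continuum $\varphi^4$ theory in $2+1$ dimensions.

**Problem 3.** Compute probabilities summed over all outgoing states in a momentum window. This requires control of time delays, a question related to asymptotic completeness (cf. [24]).

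## 6. Proofs

The dependence of the results is as follows:
$$\text{Proposition 1}\ \Longrightarrow\ \text{Lemmas 1–7}\ \Longrightarrow\ \text{Theorems 1, 3},\qquad \text{Theorem 1}\ \Longrightarrow\ \text{Theorem 2}.$$

### 6.1. The mass gap: correlation inequalities (Proposition 1)

We use four known inequalities. They hold for finite $\varphi^4$ systems with nonnegative pair couplings and arbitrary real mass terms. Write $(X*Y)(z,z')=a^2\sum_yX(z,y)Y(y,z')$, and let $G^3$ be the pointwise cube.

- **(I1)** Griffiths [4]: moments are nonnegative, increase with the pair couplings, and decrease with the mass terms.
- **(I2)** The Gaussian inequality [25]: $\langle\varphi_z\prod_i\varphi_{z_i}\rangle\le\sum_iG(z,z_i)\langle\prod_{j\ne i}\varphi_{z_j}\rangle$.
- **(I3)** The skeleton inequality [8]: $\langle\varphi_z^3\varphi_{z'}\rangle\ge3G(z,z)G(z,z')-24\lambda(G^3*G)(z,z')$.
- **(I4)** FKG and Ding–Song–Sun [9], extended to $\varphi^4$ in [10]: after any tilt $e^{\langle h,\varphi\rangle}$, with $h$ of arbitrary signs, $0\le\operatorname{Cov}_h(\varphi_z,\varphi_{z'})\le G(z,z')$. Here $G$ refers to $h=0$.

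Let $C_0$ be the covariance for $\lambda=\mu=0$, on a torus or on a strip with zero boundary rows. Its entries are nonnegative. Integration by parts gives
$$G=C_0+\mu\,C_0*G-4\lambda\,C_0*U,\qquad U(z,z')=\langle\varphi_z^3\varphi_{z'}\rangle\ge0. \tag{3}$$

*Proof of Proposition 1.* (A) We follow [8]. Allow any $a\le1$, any periods at least $1$, and $\mu=12\lambda c$ with $c$ arbitrary. On the torus all kernels depend on $z-z'$. Put
$$|Y|_\gamma=a^2\sum_ze^{\gamma|z|}|Y(z)|,\qquad X=\sup|G-C_0|+|G-C_0|_{1/2}.$$
The quantities $|C_0|_{1/2}$, $|C_0^3|_{1/2}$, $a^2\sum C_0^2$, and $|C_0(0)-c_a|$ are uniformly bounded. By (3), (I2), and (I3),
$$|G-C_0|\le12\lambda|c-G(0)|\,C_0*G+96\lambda^2\,C_0*G^3*G.$$
Young's inequality gives $X\le C\lambda(1+|c-c_a|)(1+X)^4$ for $\lambda\le1$. Now $X$ is continuous in $\lambda$ and vanishes at $\lambda=0$. Hence $X\le1$ whenever $\lambda(1+|c-c_a|)$ is small. This proves (A).

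(B) Replace $1-\mu$ by $1+\sigma-\mu$ and denote the two-point function by $G_\sigma$. Rescale lengths by $\kappa=\sqrt{1+\sigma}$. We get the model just considered, with coupling $\lambda/\kappa^2$ and $|c-c_{\kappa a}|=(\log\kappa)/2\pi$. So $|G_{\sigma_0}|_{1/2}$ is uniformly bounded for some fixed large $\sigma_0$.

Let $\chi_0$ bound the susceptibility. By (I1), $|G_\sigma|_0\le\chi_0$ for $\sigma\ge0$. Hölder's inequality gives
$$|G_\sigma|_{\theta\gamma}\le\chi_0^{1-\theta}|G_\sigma|_\gamma^\theta\qquad(0\le\theta\le1).$$
Thus $|G_{\sigma_0}|_\gamma\le2\chi_0$ for some $\gamma>0$.

By (I2), $-\partial_\sigma G_\sigma\le G_\sigma*G_\sigma$, so $\partial_\sigma(1/|G_\sigma|_\gamma)\le1$. Lowering $\sigma$ by at most $1/(4\chi_0)$ therefore keeps the norm below $4\chi_0$. Halving $\gamma$ then restores the bound $2\chi_0$. A fixed number of such steps reaches $\sigma=0$. ∎

From now on $\lambda$ is subcritical. By (I1), the bound (1) also holds on the strip with zero boundary rows: obtain it from the torus of period $2t$ by removing pair couplings. Hence by (I1) and (I4), on the torus or the strip,
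$$\|\operatorname{Cov}_h\|\le\chi/a^2\quad\text{for every tilt }h\text{ and every added nonnegative mass term.} \tag{4}$$

**Conventions.** Constants $c,C$ depend only on $\lambda,k,\zeta_j$, and not on $Q$. We assume
$$R\le\sqrt\ell,\qquad\ell^{-2Q}\le a\le\ell^{-Q},\qquad2\gamma^{-1}\log\ell\le t\le5\gamma^{-1}\log\ell, \tag{5}$$
and that $\ell$ is large in terms of $Q$. In particular $e^{Et}\le\ell^C$.

### 6.2. Sampling: stochastic localization

**Lemma 1.** On the torus or the strip, the measure $\pi\propto e^{-A+\langle h,\varphi\rangle}d\varphi$ can be sampled with total variation error $\eta$ in time polynomial in $\ell$, $1/a$, $1+|h|$, and $1/\eta$.

*Proof.* We use the Markov chain and the variance argument of [22]. Put $\theta=a^2\mu$. Given $\varphi$, draw $y=\theta\varphi+\sqrt\theta\,\mathcal N$ with $\mathcal N$ a standard normal vector. Then draw the new configuration from
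$$\pi(d\varphi\mid y)\propto e^{-A(\varphi)-\theta|\varphi|^2/2+\langle h+y,\varphi\rangle}d\varphi.$$
This chain is reversible and positive semidefinite. Its Dirichlet form is $\mathbb E\operatorname{Var}(F\mid y)$.

Realize $y$ as $y_\theta$, where $y_s=s\varphi+W_s$ and $W$ is an independent Brownian motion. The conditional law of $\varphi$ at time $s$ is $\pi$ with the added mass term $s|\varphi|^2/2$ and the added tilt $y_s$. The martingale $\mathbb E(F\mid y_s)$ has quadratic variation $|\operatorname{Cov}_s(F,\varphi)|^2ds$. By (4) and the Cauchy–Schwarz inequality,
$$\frac d{ds}\mathbb E\operatorname{Var}_sF=-\mathbb E|\operatorname{Cov}_s(F,\varphi)|^2\ge-\frac\chi{a^2}\,\mathbb E\operatorname{Var}_sF.$$
So the spectral gap is at least $e^{-\chi\mu}\ge a^C$.

Start uniformly in the unit cube. The initial density with respect to $\pi$ is at most the exponential of a polynomial in the parameters, because the quartic term confines each variable. Hence polynomially many steps suffice.

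The same density bound holds at every step. By (4), $\pi$ has a polynomially bounded mean and sub-Gaussian tails with polynomial variance. So all configurations encountered are polynomially bounded, except with probability $\eta/2$.

Finally, minus the logarithm of the density of $\pi(\cdot\mid y)$ is an explicit polynomial with Hessian at least $a^2$. Such a log-concave density can be sampled in polynomial time [23]. ∎

**Lemma 2.** Put $d=u-u'$ and $u(\sigma)=u'+\sigma d$. Let $\operatorname{Cov}_{\sigma,\tau}$ be the covariance on the strip with boundary rows $u(\sigma)$ and $u(\tau)$. Then
$$\log\Gamma(u,u')^2=-\int_0^1\!\!\int_0^1\sum_{x,y}d_xd_y\operatorname{Cov}_{\sigma,\tau}\big(\varphi_{(a,x)},\varphi_{(t-a,y)}\big)\,d\sigma\,d\tau. \tag{6}$$
Moreover, $\Gamma(u,u')$ can be found within $\eta$, with failure probability $\eta$, in time polynomial in $\ell$, $1/a$, $1+|u|+|u'|$, and $1/\eta$.

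*Proof.* The boundary rows act as a tilt on the first and last interior rows. They also contribute factors depending on $u$ alone or $u'$ alone, which cancel in $\Gamma$. Since $Z$ is symmetric, $-\log\Gamma^2$ is the mixed second difference of $\log Z$. Writing it as the integral of the mixed derivative gives (6).

To estimate (6), choose $\sigma,\tau$ uniformly and draw two independent configurations by Lemma 1. Take half the product of the two linear forms in (6), evaluated on the difference of the configurations. For exact samples this is an unbiased estimator of the integral, with polynomial variance by (4). Average polynomially many copies. Since $\Gamma\le1$ (see §6.3), an additive error in $\log\Gamma$ gives a comparable additive error in $\Gamma$. ∎

### 6.3. Small effective rank: a purity estimate

The kernel $Z$ defines the operator $\mathbf T^{t/a}$, where $\mathbf T$ is the one-step transfer operator. This $\mathbf T$ is positive and of trace class, being a Gaussian kernel multiplied on both sides by the same rapidly decaying positive function.

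Define the lattice Hamiltonian by $e^{-aH}=\mathbf T/\|\mathbf T\|$. Let $b_j(u)=a\sum_xg_j(x)u_x$. Let $w_{a,\ell}$ be (2) with this $H$, its ground state, and $b_j$ in place of $\varphi(g_j)$. Put
$$\rho=\frac{\mathbf T^{t/a}}{\operatorname{Tr}\mathbf T^{t/a}},\qquad e_u=\frac{\mathbf T^{t/2a}(\cdot,u)}{\sqrt{Z(u,u)}}.$$
Then $\|e_u\|=1$ and $\langle e_u,e_{u'}\rangle=\Gamma(u,u')$. A row of a random torus configuration has density $Z(u,u)/\operatorname{Tr}\mathbf T^{t/a}$. Averaging over this row gives
$$\rho=\mathbb E\,|e_u\rangle\langle e_u|,\qquad \rho^{1/2}b_j\rho^{1/2}=\mathbb E\,b_j(u)|e_u\rangle\langle e_u|. \tag{7}$$

**Lemma 3.** Under (5), $\operatorname{Tr}\rho^2\ge9/10$ and $\mathbb E|b_j|^2\le\ell^3$.

*Proof.* On the torus, (3) and (1) give
$$\mathbb Eu_x^2=G(z,z)\le C_0(z,z)(1+\mu\chi)\le C\log^2(1/a). \tag{8}$$
This proves the second claim.

Now let $G$ and $C_0$ refer to the strip. Using (3) once on each side gives, entrywise,
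$$G\le C_0+\mu\,C_0*C_0+\mu^2\,C_0*G*C_0. \tag{9}$$
Let $P(z)=\sum_xC_0(z,(a,x))$ and $P'(z)=\sum_yC_0(z,(t-a,y))$. These solve the free equation with boundary values $1$ and $0$. At height $s$,
$$P=\frac{\sinh\omega(t-s)}{\sinh\omega t}\le e^{-\gamma s},\qquad P'=\frac{\sinh\omega s}{\sinh\omega t}\le e^{-\gamma(t-s)},$$
where $\cosh a\omega=1+a^2/2$. On the first interior row we have the better bound $P'\le Cae^{-\gamma t}$.

Sum (9) over the first and last interior rows. Use $P(z)P'(z')\le e^{-\gamma t}e^{\gamma|z-z'|}$ and (1). We obtain
$$\sum_{x,y}G\big((a,x),(t-a,y)\big)\le\big(C\ell+\mu\ell t+\mu^2\chi\ell t\big)e^{-\gamma t}.$$
For independent rows $u,u'$, equations (6), (8), and (I4) now give
$$\mathbb E\big|\log\Gamma(u,u')^2\big|\le C\log^4(1/a)\,\ell t\,e^{-\gamma t}.$$
The right side tends to zero under (5). By (7) and Jensen's inequality,
$$\operatorname{Tr}\rho^2=\mathbb E\,\Gamma^2\ge\exp\mathbb E\log\Gamma^2\ge9/10.\qquad∎$$

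Thus the largest eigenvalue of $\rho$ is at least $9/10$, and the others are at most $1/10$. By (7), the lattice operators
$$K=e^{-tH},\qquad B_j=K^{1/2}b_jK^{1/2}\qquad\text{satisfy}\qquad\|B_j\|\le\ell^2. \tag{10}$$

For any self-adjoint $K$ with a simple isolated largest eigenvalue $p>0$ and unit eigenvector $v$, define
$$\Phi(K,B)=p^{-k-1}\big\langle v,\ B_0\widetilde F_1(K/p)B_1\cdots\widetilde F_k(K/p)B_k\,v\big\rangle,\qquad\widetilde F_j(r)=F_j(r)/r.$$
This is unchanged when $K$ and all $B_j$ are multiplied by the same positive number. For the operators (10) it equals $w_{a,\ell}$. For their continuum analogues it equals $w_\ell$.

**Lemma 4** (Stability). Suppose $K/p$ has the rest of its spectrum in $[-1/2,1/2]$. Change $K$, keeping it self-adjoint, and all $B_j$ by at most $\eta p$ in norm, where $\eta\le1/10$. Then $\Phi$ changes by at most
$$\ell^C\eta\,\big(1+\max_j\|B_j\|/p\big)^{k+1}.$$
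The same holds with $F_j$ in place of $\widetilde F_j$.

*Proof.* The ratio of the new and old $p$ is $1+O(\eta)$, and the projection onto $v$ changes by $O(\eta)$. Cut the functions off smoothly between $r=1$ and $r=2$. They vanish for $r<e^{-Et}$, so their $C^2$ norms are at most $\ell^C$.

For $F\in C^2$ supported in $[0,2]$ and self-adjoint $X,X'$, Fourier inversion and $\|e^{i\xi X}-e^{i\xi X'}\|\le|\xi|\,\|X-X'\|$ give
$$\|F(X)-F(X')\|\le C\|F\|_{C^2}\|X-X'\|.$$
Replace the factors of $\Phi$ one at a time. ∎

### 6.4. The continuum limit: hypercontractivity

Let $\varphi(s,\cdot)$ be the stationary free Gaussian Markov process on the circle, on the lattice or in the continuum. For a functional $Y$ of its path on $[0,t]$, define an operator by
$$\langle f,K[Y]f'\rangle=\mathbb E\,\overline{f(\varphi(0,\cdot))}\,Y\,f'(\varphi(t,\cdot)).$$
We use three standard facts [5, 26].

- If $|Y|\le Y'$, then $\|K[Y]\|\le\|K[Y']\|$.
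- $\|K[Y]\|\le\|Y\|_4$. Indeed, the correlation between the two ends is at most $1/2$, so Nelson's hypercontractivity bounds the $L^{4/3}$ norm of $f(\varphi(0,\cdot))f'(\varphi(t,\cdot))$ by $\|f\|_2\|f'\|_2$.
- A polynomial $Y$ of degree at most $4$ satisfies $\mathbb P(|Y|>s\|Y\|_2)\le Ce^{-c\sqrt s}$.

**Lemma 5.** Let $X_1,X_2,V_1,V_2$ be polynomials of degree at most $4$, with $V_i$ real. Suppose that, for a fixed $q\ge20$,
$$\|X_i\|_2\le\ell^2,\quad\mathbb EV_1\le\ell^2,\quad\|e^{-V_i}\|_{16}\le e^{\ell^2},\quad\|X_1-X_2\|_2+\|V_1-V_2\|_2\le\ell^{-q}.$$
Then for large $\ell$,
$$\big\|K[X_1e^{-V_1}]-K[X_2e^{-V_2}]\big\|\le\ell^{19-q}\,\big\|K[e^{-V_1}]\big\|.$$

*Proof.* Outside an event of probability $Ce^{-c\ell^4}$, we have $|X_i|\le\ell^{10}$ and both differences are at most $\ell^{8-q}$. There
$$|X_1e^{-V_1}-X_2e^{-V_2}|\le C\ell^{18-q}e^{-V_1}.$$
By Hölder's inequality, the exceptional event contributes at most $C\ell^2e^{\ell^2-c\ell^4}$ to the operator norm. This is negligible, since $\|K[e^{-V_1}]\|\ge\mathbb Ee^{-V_1}\ge e^{-\ell^2}$. ∎

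**Lemma 6.** If $Q$ is large enough, then $|w_{a,\ell}-w_\ell|\le1/\ell$ under (5).

*Proof.* In both theories the Feynman–Kac formula gives, up to a common positive factor,
$$K=K[e^{-V}],\qquad B_j=K[X_je^{-V}].$$
Here $X_j$ is the field smeared with $g_j$ at time $t/2$, and $V$ is the interaction on the strip, normalized to mean zero. We pass from the lattice to the continuum through a cutoff $N=\ell^{Q_1}$ on spatial momenta, where $Q_1$ is large and $Q$ is much larger.

**Step 1: removing high modes.** This step applies to both theories. Let $V_N$ be the Wick-ordered interaction of the modes with momentum at most $N$, and let $X_{j,N}$ be their contribution to $X_j$. Denote the full and truncated free covariances on the cylinder by $C_0$ and $C_N$. For the Wick-ordered interaction,
$$\|V-V_N\|_2^2=24\lambda^2\iint(C_0^4-C_N^4)\le C\ell t\,\|C_0-C_N\|_{L^2}\big(\|C_0\|_{L^6}^3+\|C_N\|_{L^6}^3\big)\le C\ell t/N.$$
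The last bound follows from the Plancherel and Hausdorff–Young inequalities, uniformly in $a$.

On the lattice, $c_a$ differs from the variance on the cylinder by $O(a+e^{-\ell/2})$. This adds at most $C\ell t(a+e^{-\ell/2})$ to $\|V-V_N\|_2$. Also $\|X_j\|_2^2\le CR^3$ and $\|X_j-X_{j,N}\|_2^2\le CR^3/N$.

Pointwise, $V_N\ge-C\ell t\log^2N$, and on the lattice $V\ge-C\ell t\log^2(1/a)$. In the continuum, use the first of these bounds and the tail estimate for $V-V_{N'}$ at every dyadic $N'\ge(\ell t)^9$. This is Nelson's argument, and it gives
$$\|e^{-V}\|_{16}\le\exp\big(C\ell t\log^2(\ell t)\big).$$
So Lemma 5 applies, with $q$ as large as we wish.

After this replacement, each of $K$ and $B_j$ is the tensor product of a low-mode operator with the free high-mode evolution. The latter is within $e^{-cNt}$ of its vacuum projection. Replacing it by that projection leaves just the low-mode system.

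**Step 2: comparing low modes.** Use the Fourier coefficients of the field as coordinates in both theories. For a mode of momentum $\kappa$, put $\omega^2=1+\kappa^2$ and $\hat\omega^2=1+4a^{-2}\sin^2(\kappa a/2)$.

Up to constants, the free one-step kernels between values $y,y'$ are the exponentials of minus
$$\frac{(y-y')^2}{2a}+\frac{a\hat\omega^2}4(y^2+y'^2)\qquad\text{and}\qquad\frac{\omega(y-y')^2}{2\sinh a\omega}+\frac\omega2\tanh\frac{a\omega}2\,(y^2+y'^2).$$
The first is the lattice kernel and the second is the continuum one. Their coefficients differ by $O(aN^2)$ and $O(a^3N^4)$ respectively.

Let $S$ be the sum of the differences over all low modes and time steps. In the continuum process $\|(y-y')^2\|_2\le Ca$, so $\|S\|_2\le C\ell t\,aN^3$. Since $S$ is quadratic and this norm is small, $\|e^{-S}\|_{16}\le2$. Thus the lattice operators are Feynman–Kac operators for the *continuum* process, with $S$ added to the lattice interaction.

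The spatial sum of the low-mode quartic polynomial equals its integral, because $4N<2\pi/a$. Three errors remain: the change of Wick constant, the Riemann sum in time, and the Riemann sums defining $X_{j,N}$. Each is at most $a^{1/2}(\ell N)^C$ in $L^2$. Lemma 5 applies again if $Q$ is large enough.

**Step 3.** We have joined the two theories by five replacements. Each changes $K$ and $B_j$ by at most $\ell^{-q'}\|K\|$, where $q'$ can be made arbitrarily large. By Lemma 3 and (10), the hypotheses of Lemma 4 hold at the start, with room to spare, and $\|B_j\|/p\le\ell^3$ throughout. Lemma 4 completes the proof. ∎

### 6.5. The infinite-volume limit: polynomial approximation

**Lemma 7.** For $a=\ell^{-2Q}$, $R\le\sqrt\ell$, and large $\ell$, we have $|w_{a,\ell}-w_{a,3\ell}|\le1/\ell$.

*Proof.* First compare Euclidean correlations of $k+1$ fields at points $z_i$ with spatial coordinates in $[-R,R]$ and arbitrary times. On either circle, gradually turn off the pair couplings crossing the ends of $(-\ell/2,\ell/2)$. Both systems then reduce to the same system on this interval.

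The derivative along the interpolation is a sum of covariances over the crossing bonds $y\sim y'$. By (I1) and (I2),
$$0\le\operatorname{Cov}\Big(\prod_i\varphi_{z_i},\ \varphi_y\varphi_{y'}\Big)\le\sum_iG(y,z_i)\Big\langle\varphi_{y'}\prod_{j\ne i}\varphi_{z_j}\Big\rangle.$$
The last factor is at most a power of $\log(1/a)$, by (I2) and (8). By (1), summation over the bonds gives at most $\ell^{CQ}e^{-\gamma\ell/4}$. This is uniform in the time period. So it also bounds the difference of ground-state correlations, including those smeared with the $g_j$.

Take $t$ as in Algorithm 1; it satisfies (5) for both circles. With the operators (10),
$$w_{a,\ell}=\big\langle\Omega,\ B_0Y_1(e^{-H})B_1\cdots Y_k(e^{-H})B_k\,\Omega\big\rangle,\qquad Y_j(r)=r^{-t}f_j(-\log r).$$
For each fixed $q$, Jackson's theorem gives polynomials $P_j$ of degree $n$ with
$$\sup_{[0,1]}|Y_j-P_j|\le C_q\,e^{Et}\big((R+t)/n\big)^q.$$
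Choose $n=\lfloor c\ell\rfloor$ and $q$ large. By (10), replacing $Y_j$ by $P_j$ costs at most $1/(3\ell)$ on each circle.

Expansion in Chebyshev polynomials shows that the absolute values of the coefficients of $P_j$ sum to at most $C^n\sup_{[0,1]}|P_j|$. Every monomial produces a Euclidean correlation. So the two polynomial expressions differ by at most $C^{kn}\ell^{CQ}e^{-\gamma\ell/4}$. For small $c$ this is below $1/(3\ell)$. ∎

### 6.6. Correctness of the algorithm (Theorems 1 and 3)

*Proof of Theorem 1.* Apply Lemma 6 on the circles of lengths $\ell$ and $3\ell$, with $a=\ell^{-2Q}$, and apply Lemma 7 between them. We get $|w_\ell-w_{3\ell}|\le3/\ell$. Hence $w_\infty$ exists, and
$$|w_{a,\ell}-w_\infty|\le6/\ell. \tag{11}$$

Suppose first that the rows and overlaps are exact. Let $L\colon\mathbb C^M\to L^2$ have columns $e_{u^i}/\sqrt M$. Then $L^*L=\widehat\Gamma$. By (7), the operators $LL^*$ and $LD_jL^*$ are empirical means with expectations $\rho$ and $\rho^{1/2}b_j\rho^{1/2}$. By Lemma 3, their mean squared Hilbert–Schmidt errors are at most $\ell^3/M$.

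For large $Q$, Chebyshev's inequality and Lemma 4 give, with probability at least $0.9$,
$$\big|\Phi\big(LL^*,(LD_jL^*)_j\big)-w_{a,\ell}\big|\le1/\ell.$$
The top unit eigenvector of $LL^*$ is $Lv/\sqrt p$, and
$$L^*\widetilde F_j(LL^*/p)L=p\,F_j(\widehat\Gamma/p).$$
Substitution shows that this value of $\Phi$ is exactly the output of Algorithm 1.

With probability at least $0.9$, all $|u^i|$ and $\|D_j\|$ are bounded by a fixed power of $\ell$. Entrywise errors $\ell^{-Q'}$ in $\Gamma$ change $\widehat\Gamma$ by at most $\ell^{-Q'}$ in norm. For large $Q'$, Lemma 4 bounds the resulting change of the output by $1/\ell$.

Lemmas 1 and 2 supply the rows and overlaps in polynomial time, with total failure probability at most $0.1$. The matrix computations, to accuracy $1/\ell$, also take polynomial time. Together with (11), the error is at most $9/\ell<\delta$. ∎

*Proof of Theorem 3.* Take $a=1$ and $t=2\lceil(d+1)\gamma^{-1}\log\ell\rceil$. In Lemma 1 use $\theta=|\sigma|+1$; the spectral gap is then bounded below by a constant.

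In Lemma 3, (1) directly gives $\mathbb Eu_x^2\le\chi$, and bounds the sum of $G$ over the two rows by $\chi\ell^de^{-\gamma(t-2)}$. In Lemma 7, cut along the faces of a spatial cube. The remaining arguments are unchanged apart from powers of $\ell$, and Lemma 6 is not needed.

If $\sigma>0$, integration by parts as in (3) bounds $G$ by the free covariance with squared mass $\sigma$. This implies (1). ∎

### 6.7. Scattering: Haag–Ruelle theory (Theorem 2)

*Proof of Theorem 2.* **Step 1: small coupling.** We quote the following facts for small $\lambda$.

- The theory constructed in [3] satisfies the Wightman axioms and has an isolated one-particle mass, coupled to the field.
- The Euclidean correlations on the circle converge to those of this theory as $\ell\to\infty$ (independence of boundary conditions; see [6, 7]).
- The bound on $(H+1)^{-1/2}\varphi(g)(H+1)^{-1/2}$ holds in this theory, and uniformly on large circles [4, 6].

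Approximate $e^{2\xi}f_j(\xi)$ uniformly on $[0,\infty)$ by polynomials in $e^{-\xi}$. The last two facts then show that $w_\infty$ is given by (2) in the theory of [3]. With Proposition 1, this shows that $\lambda$ has a particle.

**Step 2: mass and normalization.** Put $\omega(p)=\sqrt{m^2+p^2}$ and $\hat g(p)=\int g(x)e^{-ipx}dx$. Fix a smooth $f\ge0$ supported in $(0,m_1)$ with $f(m)>0$, and a real $g\in C_c^\infty$ with nonzero integral. Then
$$W[g,f]:=\langle\Omega,\varphi(g)f(H)\varphi(g)\Omega\rangle=\mathsf Z\int|\hat g(p)|^2f(\omega(p))\,\frac{dp}{4\pi\omega(p)}>0.$$
Consequently
$$m^2=\frac{W[g,\xi^2f]-W[g',f]}{W[g,f]}.$$
Theorem 1 therefore computes $m$, and then $\mathsf Z$, in time polynomial in the inverse accuracy.

**Step 3: finite times.** Choose a smooth function $\beta$ supported in $(0,m_1^2)$ and equal to $1$ near $m^2$. Define
$$J_{j,\tau}(s,x)=\iint_{p_0>0}e^{-ip_0s+ipx+i(p_0-\omega(p))\tau}\,\beta(p_0^2-p^2)\,\psi_j(p)\,\frac{\sqrt{\omega(p)}}{2\pi^{3/2}\sqrt{\mathsf Z}}\,dp_0\,dp.$$
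For every $\tau$, the vector $\varphi(J_{j,\tau})\Omega$ is the one-particle state $\psi_j$. Put
$$\mathcal A_\tau=\Big\langle\prod_{j>n}\varphi(J_{j,\tau})\,\Omega,\ \prod_{j\le n}\varphi(J_{j,-\tau})\,\Omega\Big\rangle.$$
For disjoint velocity supports, the Haag–Ruelle theorem gives $\mathcal A_\tau\to\mathcal A$ faster than any power of $1/\tau$ [11, 4]. Apply the uniform boundedness principle to the multilinear forms $\tau(\mathcal A_\tau-\mathcal A)$. It gives an $r$ such that
$$|\mathcal A_\tau-\mathcal A|\le\frac C\tau\prod_j\|\psi_j\|_{C^r}\qquad(\tau\ge1).$$
So a value of $\tau$ polynomial in $R/\delta$ suffices.

**Step 4: reduction to Theorem 1.** Each factor in $\mathcal A_\tau$ transfers bounded energy. So, without changing $\mathcal A_\tau$, we may insert $\zeta(H)$ between neighboring factors. Here $\zeta$ is a fixed smooth cutoff equal to $1$ on a large enough interval.

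Since $\varphi(s,x)=e^{isH}\varphi(x)e^{-isH}$, the number $\mathcal A_\tau$ becomes an integral, over $n+n'$ times, of correlation functions (2). Their spatial test functions are the time slices of the $J_{j,\pm\tau}$ or their conjugates.

Increase $r$ if necessary. Integration by parts shows that $J_{j,\pm\tau}$ and its first few derivatives are bounded by
$$CR\,\tau^{r'}(1+|s|+|x|)^{-r'}$$
for as large a fixed $r'$ as we need. By the assumed bound on the field, we may therefore cut off $s$ and $x$ smoothly at a size polynomial in $R/\delta$.

The remaining integral has fixed dimension, a domain of polynomial size, and a polynomially bounded integrand. Estimate it by averaging over polynomially many random points. Each value is supplied by Theorem 1, with the failure probability reduced by taking medians of repeated runs.

The functions $J_{j,\pm\tau}$ are computed by quadrature. Their dependence on $m$ and $\mathsf Z$ is Lipschitz with polynomial constants, so Step 2 provides enough accuracy. ∎

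### Underwater rocks

The polynomial approximation of Lemma 7 cannot be used for the lattice step. It amplifies errors exponentially, which is affordable only for finite-volume errors, because those are exponentially small. This is why Lemma 6 compares operators rather than Euclidean correlations.

The factor $\log^4(1/a)$ in Lemma 3 is also essential. A power of $1/a$ in its place would force $t\ge c\log(1/a)$. The amplification $e^{Et}$ could then outweigh the gain from refining the lattice.

The exponents are large and depend on the energy and on the constants in (1). We make no claim of practical efficiency. Beyond small coupling, the existence of an isolated particle is an assumption of Theorem 2; Theorem 1 does not need it.
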